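\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bE}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\B}{\mathrm B}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
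\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{$P=W$ is determined by the cup product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $P=W$ theorem says that one particular homeomorphism, that of non-abelian Hodge theory, matches the perverse filtration of the Hitchin system with the weight filtration of the character variety. We prove that both filtrations are determined by the cup product alone, for $\GL_n$ and $\PGL_n$ in every rank, every coprime degree and every genus $g\ge2$. Thus $P=W$ holds for every homotopy equivalence between the two spaces. We also compute the full automorphism group of the cohomology ring, and show that for $\PGL_n$ the ring has no derivations of negative degree. The key is a family of relations, valid in all ranks, which exhibits each tautological generator of degree at least five as the unique solution of a linear equation built from earlier generators.
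\end{abstract}

\maketitle

\section{Introduction}

\subsection{Higgs bundles and character varieties}

Fix a smooth complex projective curve $C$ of genus $g\ge2$, and coprime integers $n\ge2$ and $d$. We write $\M_\Dol(\GL_n)$ for the moduli space of stable Higgs bundles of rank $n$ and degree $d$ on $C$. Fixing the determinant and requiring the Higgs field to be traceless gives $\M_\Dol(\SL_n)$. Our main object is the quotient
\[
\M=\M_\Dol(\PGL_n)=\M_\Dol(\SL_n)/\Jac(C)[n].
\]
It has dimension $2r$, where
\[
r=(n^2-1)(g-1).
\]
The stable bundles with fixed determinant form a smooth projective subvariety $\N\subset\M_\Dol(\SL_n)$ of dimension $r$.

For each of the three groups $G$, non-abelian Hodge theory gives a homeomorphism from $\M_\Dol(G)$ to an affine variety $\M_\B(G)$, the twisted character variety. For $\GL_n$ it parametrizes the solutions of $\prod_{i=1}^g[A_i,B_i]=e^{2\pi\sqrt{-1}\,d/n}$ up to conjugation.

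Cohomology is taken with complex coefficients, and all algebra homomorphisms preserve the cohomological degree. We put $H=H^*(\M)$. Since $\M_\B(\PGL_n)$ is affine, $H^i=0$ for $i>2r$. Moreover
\begin{equation}\label{product}
H^*(\M_\Dol(\GL_n))=H\otimes\Lambda,\qquad \Lambda=H^*(\Jac(C)).
\end{equation}

\subsection{Generators and weights}\label{generators}

Let $\omega\in H^2(C)$ be the class of a point, and put $\langle e,e'\rangle=\int_Cee'$ for $e,e'\in H^1(C)$. Let $z_1,\dots,z_n$ be the Chern roots of a universal bundle $\bE$, and let $\bar z$ be their average. The classes
\[
T_k=\sum_{i=1}^n(z_i-\bar z)^k\in H^{2k}(\M\times C)
\]
do not depend on the choice of $\bE$, and $T_1=0$. For a class $X$ on $\M\times C$ and $\xi\in H^*(C)$ we write $[X]_\xi=\int_CX\xi$. The \emph{generators} are the classes
\[
a_k=[T_k]_\omega\in H^{2k},\qquad b_k(e)=[T_k]_e\in H^{2k-1},\qquad f_k=[T_k]_1\in H^{2k-2},
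\]
where $2\le k\le n$ and $e$ runs over a basis of $H^1(C)$. They generate $H$, by Hausel and Thaddeus \cite{HT1} for $n=2$ and by Markman \cite{Ma} in general. We set
\[
\alpha=-f_2/2 ,
\]
and note that $f_3=0$ when $n=2$.

Shende \cite{Sh} proved that on the character variety $[T_k]_\xi$ has Hodge type $(k,k)$. Hence $H$ has a second multiplicative grading, by \emph{weight}:
\[
H=\bigoplus_w H_w,\qquad a_k,\ b_k(e),\ f_k\in H_k .
\]
It splits Deligne's weight filtration: $W_{2k}H=W_{2k+1}H=\bigoplus_{w\le k}H_w$. In \eqref{product}, the weight of a class in $\Lambda$ is its degree.

The group $\GSp(2g,\C)$ of symplectic similitudes of $H^1(C)$ acts on the algebra $H^*(C)$. Define $\nu(\sigma)$ by $\sigma\omega=\nu(\sigma)\omega$. Then
\begin{equation}\label{action}
(t,\sigma)\cdot[T_k]_\xi=t^k\,\nu(\sigma)^{-1}\,[T_k]_{\sigma\xi}
\end{equation}
defines an action of $\C^\times\times\GSp(2g,\C)$ on the algebra $H$. Indeed, the ideal of relations is stable under $t$ and under scalar $\sigma$, since it is homogeneous for degree and weight. It is stable under the Zariski dense subgroup $\Sp(2g,\Z)$ of $\Sp(2g,\C)$, since the mapping class group acts on the character variety.

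\subsection{The Hitchin map and $P=W$}

The Hitchin map is a proper map from $\M_\Dol(G)$ to an affine space. It defines the perverse filtration $P_\bullet$ on cohomology. The following statement was conjectured by de Cataldo, Hausel and Migliorini, who proved it for $n=2$ in \cite{dCHM}.

\begin{theorem}[$P=W$; \cite{MS,HMMS,MSY}]\label{pw}
For $G=\GL_n$ or $\PGL_n$, the non-abelian Hodge homeomorphism identifies $P_kH^*(\M_\Dol(G))$ with $W_{2k}H^*(\M_\B(G))$. In particular, $P_kH=\bigoplus_{w\le k}H_w$.
\end{theorem}

Recent preprints extend this to $\SL_n$ in all ranks \cite{OA}, and to reductive groups on punctured curves with generic monodromy \cite{Su}.

One may ask how much geometry is needed to find the filtration. Chiarello, Hausel and Szenes \cite{CHS} showed in rank two that the Hitchin map can be traded for the $\C^\times$-equivariant intersection numbers of $\M$, and they proposed this as a route to $P=W$. De Cataldo, Maulik and Shen \cite{dCMS} showed that $P=W$ is equivalent to the multiplicativity of $P_\bullet$. With Zhang \cite{dCMSZ}, they constructed a family of ring isomorphisms between the moduli spaces of different degrees, parametrized by $\GSp(2g,\C)$, and proved that these particular isomorphisms preserve $P_\bullet$.

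These results leave open whether $P_\bullet$ can be found from the ordinary cohomology ring, with no circle action, Hitchin map or universal bundle. Hard Lefschetz does not settle this. By Mellit's curious hard Lefschetz theorem \cite{Me}, the monodromy filtration of the nilpotent operator $\alpha$ is
\begin{equation}\label{opposite}
L^k=\bigoplus_{w\ge k}H_w ,
\end{equation}
which is \emph{opposite} to $P_\bullet$. The classes $a_k$, $f_{k+1}$ and $\alpha^k$ have the same degree, and their weights are $k$, $k+1$ and $2k$. A substitution such as $a_k\mapsto a_k+f_{k+1}+\alpha^k$ respects $L^\bullet$ but not $P_\bullet$.

\subsection{The rigidity theorem}

Our main result says that no such substitution is compatible with the relations.

\begin{theorem}[Rigidity]\label{main}
Let $\M$ and $\M'$ be two of the $\PGL$-moduli spaces above, of the same dimension. The curves, ranks and degrees may differ. Every algebra homomorphism $H^*(\M)\to H^*(\M')$ which is nonzero on $H^2$ preserves the grading by weight. In particular, it is strictly compatible with the perverse filtrations.
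\end{theorem}

The proof also determines all the symmetries of the ring.

\begin{theorem}\label{aut}\leavevmode
\begin{enumerate}
\item The map $\C^\times\times\GSp(2g,\C)\to\Aut(H)$ given by \eqref{action} is surjective. It is an isomorphism for $n\ge3$, and its kernel is $\{(\pm1,1)\}$ for $n=2$.
\item $H$ has no nonzero derivation of negative degree.
\item Every isomorphism $H\otimes\Lambda\to H'\otimes\Lambda'$ between the cohomology rings of two $\GL$-moduli spaces is the tensor product of isomorphisms $H\to H'$ and $\Lambda\to\Lambda'$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}\leavevmode
\begin{enumerate}
\item Let $G=\GL_n$ or $\PGL_n$. For \emph{every} homotopy equivalence $\Psi\colon\M_\Dol(G)\to\M_\B(G)$ we have $P_k=\Psi^*W_{2k}$. The two coprime degrees may differ.
\item There is a unique derivation of $H$ of degree $0$ which acts by $2$ on $H^2\oplus H^3$. The subspace $P_kH$ is the sum of its eigenspaces with eigenvalue at most $k$.
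\item $P_\bullet$ is the only multiplicative filtration of $H$ by graded subspaces which is opposite to $L^\bullet$.
\item Let $X$ be any complex algebraic variety with an algebra isomorphism $H^*(X)\cong H$. If $H^2(X)$ and $H^3(X)$ are pure of weight $4$, then $W_{2k}H^*(X)$ corresponds to $P_kH$ for all $k$. If they are pure of weights $2$ and $3$, then every $H^i(X)$ is pure of weight $i$.
\item For every fibration with fibre $\M$ and trivial monodromy on $H$, the Serre spectral sequence with complex coefficients degenerates at $E_2$.
\end{enumerate}
\end{corollary}

Results of this kind are classical for homogeneous spaces. See Hoffman \cite{Ho} for endomorphisms of the cohomology of Grassmannians, and Meier \cite{Mei} for derivations of negative degree. There one starts from a presentation of the ring. Here we need no presentation: a few relations of high degree suffice. We obtain them from the operators of Hausel, Mellit, Minets and Schiffmann \cite{HMMS}. Our results therefore build on a proof of Theorem \ref{pw} and do not give an independent one.

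\subsection{Contents of the paper}

In Section 2 we extract from \cite{HMMS} a second order differential operator $F$ on $H$ which forms an $\mathfrak{sl}_2$-triple with $\alpha$. We also show that two intersection numbers on $\N$ do not vanish.

In Section 3 we prove that for each generator $u\ne f_2$, the class $\alpha^{r+2-\deg u}u$ is a polynomial in earlier generators (Theorem \ref{relations}). Proposition \ref{injective} shows that this power of $\alpha$ can be cancelled when $\deg u\ge5$.

In Section 4 we treat the generators of degree at most $4$ and prove the results stated above. We end with examples showing that Theorem \ref{main} fails for $\SL_2$, and fails without the hypothesis on $H^2$.

\section{The Lefschetz operator and its adjoint}

\subsection{Restriction to $\N$}\label{restriction}

By Atiyah and Bott \cite{AB}, the restrictions of the generators generate $H^*(\N)$. They satisfy no relation in degrees less than twice the codimension of the unstable locus, and this codimension is at least $(n-1)(g-1)+1$. In particular:
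\begin{itemize}
\item $H^2(\N)$ is spanned by $\alpha$, so $\alpha$ is a nonzero rational multiple of an ample class and $\alpha^r\neq0$;
\item $b_2\colon H^1(C)\to H^3(\N)$ is an isomorphism, hence so is $b_2\colon H^1(C)\to H^3$;
\item $f_3\ne0$ in $H^4(\N)$ if $n\ge3$.
\end{itemize}

\subsection{Hecke operators}

Let $\fM$ be the stack of stable Higgs bundles of rank $n$ and degree $d$. Put $S_k=\sum_iz_i^k\in H^{2k}(\fM\times C)$. Then $H^*(\fM)$ is the free graded-commutative $H$-algebra on the classes $[S_1]_\omega$ and $[S_1]_e$. From now on all commutators are graded.

\begin{theorem}[\cite{HMMS}]\label{hecke}
Let $V=H^*(\fM)[x]$, where $x$ is a variable of degree $0$. For $k,l\ge0$ there are operators $D_{k,l}(\xi)$ on $V$, linear in $\xi\in H^*(C)$ and of degree $2k-2+\deg\xi$, such that
\begin{equation}\label{H2}
[D_{k,l}(\xi),D_{k',l'}(\eta)]=(lk'-kl')\,D_{k+k'-1,\,l+l'-1}(\xi\eta).
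\end{equation}
We have $D_{0,0}(\xi)=n\int_C\xi$. The subspace $H^*(\fM)\subset V$ is an eigenspace of $D_{1,0}(1)$, and $D_{k,0}(\xi)$ acts on it as multiplication by $[S_k]_\xi$.
\end{theorem}

This is the action of the Hamiltonian vector fields of the plane, with coefficients in $H^*(C)$. We have indexed it so that the tautological classes are the $D_{k,0}$. The normalization of $\bE$ involves a twist by a rational line bundle on $C$, which has no effect on the $T_k$.

We will use only the following consequence. Its proof is the removal of the centre of mass performed in \cite{HMMS}, applied to the odd variables as well.

\begin{proposition}\label{F}
There is an operator $F$ on $H$, of degree $-2$ and weight $-2$, with the following properties.
\begin{enumerate}
\item The operator $h=[\alpha,F]$ acts on $H_w$ by $w-r$, and $(\alpha,h,F)$ is an $\mathfrak{sl}_2$-triple.
\item $F$ is a differential operator of order at most two. That is, $F(1)=0$ and
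\[
\{u,v\}=F(uv)-F(u)v-uF(v)
\]
is a derivation in each argument. For $k,l\ge2$ we have
\begin{equation}\label{symbol}
\big\{[T_k]_\xi,[T_l]_\eta\big\}=kl\,\Big[T_{k+l-2}-\tfrac1nT_{k-1}T_{l-1}\Big]_{\xi\eta}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
To avoid signs, we multiply odd classes on $C$ by auxiliary odd parameters. Put $q(\xi)=D_{1,0}(\xi)$ and $p(\xi)=D_{0,1}(\xi)$. The $p$'s commute with each other, so do the $q$'s, and $[p(\xi),q(\eta)]=n\int_C\xi\eta$. Hence they generate a Weyl--Clifford algebra $\mathcal W$.

Let $\mathcal A$ be the graded-commutative algebra generated by the $D_{k,0}(\xi)$. We regard $S_k$ as the element of $\mathcal A\otimes H^*(C)$ with $[S_k]_\xi=D_{k,0}(\xi)$. Then
\[
T_k=\sum_j\binom kj(-S_1/n)^{k-j}S_j
\]
also lies in $\mathcal A\otimes H^*(C)$. By \eqref{H2}, $\ad p(\xi)$ is the derivation $S_k\mapsto k\xi S_{k-1}$, which kills $T_k$. So the operators $[T_k]_\eta$ commute with $\mathcal W$.

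By \eqref{H2}, the operators
\[
E'=-\tfrac12D_{2,0}(1),\qquad h'=D_{1,1}(1),\qquad F'=\tfrac12D_{0,2}(1)
\]
form an $\mathfrak{sl}_2$-triple. It acts on the span of the $p$'s and $q$'s and preserves the commutator pairing. The oscillator representation implements this action by a triple $(E'',h'',F'')$ of quadratic elements of $\mathcal W$. Here $E''=-\frac1{2n}[S_1^2]_1$, and $F''$ is quadratic in the $p$'s. The differences
\[
E'-E''=-\tfrac12[T_2]_1=\alpha,\qquad h=h'-h'',\qquad F=F'-F''
\]
commute with $\mathcal W$. Hence they commute with $E'',h'',F''$, and so they also form an $\mathfrak{sl}_2$-triple.

Since $F$ commutes with $q(1)$, it preserves $H^*(\fM)$. The operators $p(1)$ and $p(e)$ have negative degree, so they kill $1$, and they commute with multiplication by $H$. Thus they act on $H^*(\fM)$ as the constant vector fields in the variables $q(\omega)$, $q(e)$, and their common kernel is $H$. It follows that $F$ preserves $H$.

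Next, \eqref{H2} gives $[[F',[S_k]_\xi],[S_l]_\eta]=kl\,[S_{k+l-2}]_{\xi\eta}$. By the Leibniz rule, for polynomials $X,Y$ in the $S_k$ the double commutator $[[F',[X]_\xi],[Y]_\eta]$ lies in $\mathcal A$. On $H^*(\fM)$ it acts as multiplication by
\[
\Big[\sum_{i=1}^n\frac{\partial X}{\partial z_i}\frac{\partial Y}{\partial z_i}\Big]_{\xi\eta}.
\]
Take $X=T_k$ and $Y=T_l$. We may then replace $F'$ by $F$, because $F''\in\mathcal W$. Since
\[
\partial T_k/\partial z_i=k\big((z_i-\bar z)^{k-1}-\tfrac1nT_{k-1}\big),
\]
we obtain the right hand side of \eqref{symbol}. Thus the double commutators of $F$ with the generators are multiplication operators. Also $F(1)=0$ for degree reasons. This proves (2).

Taking $k=2$ in \eqref{symbol} gives $[h,u]=-\{\alpha,u\}=\wt(u)\,u$ for each generator $u$. So $h$ acts on $H_w$ by $w-r'$ for some constant $r'$. As $1$ is a lowest weight vector of a finite-dimensional module, $r'$ is the largest integer with $\alpha^{r'}\ne0$. This integer is $r$, by \S\ref{restriction} and the vanishing of $H^{2r+2}$.
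\end{proof}

In particular we recover curious hard Lefschetz:
\begin{equation}\label{HL}
\alpha^{r-w}\colon H_w\xrightarrow{\ \sim\ }H_{2r-w}\qquad(w\le r).
\end{equation}

\subsection{Defects}

Following \cite{CHS}, we call $\df=\deg-\wt$ the \emph{defect}. It is preserved by $\alpha$ and by $F$. On the generators,
\[
\df a_k=k,\qquad \df b_k(e)=k-1,\qquad\df f_k=k-2 .
\]
So $f_2=-2\alpha$ is the only generator of defect $0$. The generators of defect $1$ are the $b_2(e)$ and, if $n\ge3$, $f_3$.

The quantity $2\wt-\deg$ equals $0$, $1$, $2$ on $a_k$, $b_k(e)$, $f_k$ respectively, and $F$ lowers it by $2$. Therefore
\begin{equation}\label{firstorder}
Fa_k=Fb_k(e)=0,\qquad Ff_k\text{ is a polynomial of weight $k-2$ in }a_2,\dots,a_n .
\end{equation}
In particular $Ff_3=0$. Since $hf_3=(3-r)f_3$, this gives
\begin{equation}\label{f3}
\alpha^{r-2}f_3=0 .
\end{equation}

\subsection{Two intersection numbers}

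\begin{lemma}\label{numbers}\leavevmode
\begin{enumerate}
\item There are $e,e'\in H^1(C)$ with $\int_\N\alpha^{r-3}b_2(e)b_2(e')\ne0$.
\item If $n\ge3$, then $\int_\N\alpha^{r-4}f_3^2\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from hard Lefschetz and Poincar\'e duality for $H^3(\N)$.

For (2), note that $H^{2r-2}(\N)$ is spanned by $\alpha^{r-1}$. Hence multiplication by $\alpha$ is injective on it, and \eqref{f3} implies $\alpha^{r-3}f_3=0$ on $\N$. So $f_3$ is a primitive class on $\N$. It is nonzero, rational and of type $(2,2)$. The Hodge--Riemann bilinear relations give the claim.
\end{proof}

\section{A relation for each generator}

\subsection{The relation attached to a class}

\begin{lemma}\label{projector}
Let $y\in H_w$, and suppose that $s=r+1-w\ge0$. Then
\begin{equation}\label{proj}
\sum_{m\ge0}\frac{(-1)^m}{m!\,(s+m)!}\;\alpha^{s+m}F^my=0 .
\end{equation}
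\end{lemma}

\begin{proof}
We use the classical extremal projector of $\mathfrak{sl}_2$. We have $hy=(1-s)y$ and $F\alpha^m=\alpha^mF-m\alpha^{m-1}(h+m-1)$. Hence
\[
F\alpha^mF^my=\alpha^mF^{m+1}y+m(s+m)\,\alpha^{m-1}F^my .
\]
It follows that $F$ kills $\hat y=\sum_m\frac{(-1)^m}{m!(s+m)!}\alpha^mF^my$. In a finite-dimensional module, a vector killed by $F$ and of $h$-eigenvalue $1-s$ is killed by $\alpha^s$.
\end{proof}

By \eqref{symbol} and \eqref{firstorder}, $F(b_2(e)b_2(e'))=4\langle e,e'\rangle a_2$. We apply the lemma to $b_2(e)b_2(e')$ and to $b_2(e)b_2(e')a_2$. Both are killed by $F^2$, and we find
\begin{align}
(r-2)\,\alpha^{r-3}\,b_2(e)b_2(e')&=4\langle e,e'\rangle\,\alpha^{r-2}a_2,\label{R1}\\
(r-4)\,\alpha^{r-5}\,b_2(e)b_2(e')\,a_2&=4\langle e,e'\rangle\,\alpha^{r-4}a_2^2\qquad(r\ge5).\label{R2}
\end{align}
Together with Lemma \ref{numbers}(1), the first relation shows that
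\begin{equation}\label{a2}
\alpha^{r-2}a_2\ne0 .
\end{equation}

\begin{remark}
For $n=2$ all the relations were found in \cite{HT2}. In that case \eqref{R1} can be checked against Thaddeus's intersection numbers on $\N$ \cite{Th}. In his notation, the ratio of $\int_\N\alpha^{3g-6}\gamma$ to $\int_\N\alpha^{3g-5}\beta$ is $-g/(6g-10)$. This agrees with \eqref{R1}, up to the sign convention for $\gamma$.
\end{remark}

\subsection{The general relation}

We now apply Lemma \ref{projector} to products of generators of defect one.

\begin{definition}
The \emph{type} of a generator $[T_k]_\xi$ is $\deg\xi$. Thus $f_k$, $b_k(e)$, $a_k$ have types $0$, $1$, $2$. A generator $v$ \emph{precedes} a generator $u$ if $\df v<\df u$, or if the defects are equal and $v$ has the larger type.
\end{definition}

\begin{theorem}\label{relations}
Let $u\neq f_2$ be a generator. Then $\deg u\le r+1$, and
\begin{equation}\label{key}
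\alpha^{\,r+2-\deg u}\;u=Q_u ,
\end{equation}
where $Q_u$ is a polynomial in the generators preceding $u$. It is homogeneous of the same degree and weight as the left hand side.
\end{theorem}

\begin{proof}
We have $\deg u\le2n\le n^2\le r+1$.

\emph{Step 1: lifting $F$.} Let $A$ be the free graded-commutative algebra on the generators, and let $\pi\colon A\to H$ be the natural map. The algebra $A$ is graded by degree, by weight and by type, all extended additively to monomials. The generators are the components of elements $T_2,\dots,T_n$ of $A\otimes H^*(C)$. We put $T_1=0$, and define $T_m$ for $m>n$ by Newton's identities. Such a $T_m$ is a polynomial in $T_2,\dots,T_n$ with no constant or linear term.

Let $\widetilde F$ be the operator of order at most two on $A$ which kills $1$, whose bracket on generators is \eqref{symbol}, and whose values on generators are polynomials chosen as in \eqref{firstorder}. Then $\pi\widetilde F=F\pi$, and $\widetilde F$ has degree $-2$ and weight $-2$.

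\emph{Step 2: the part which preserves type.} By the K\"unneth formula, $[T_{k_1}\cdots T_{k_j}]_\xi$ has type $\deg\xi+2(j-1)$ when $2\le k_i\le n$. Also, by \eqref{firstorder}, every monomial of $\widetilde Ff_k$ has positive type if $k\ge3$. Hence
\[
\widetilde F=F_0+(\text{terms which raise the type}),
\]
where $F_0$ preserves the type.

Let $A'\subset A$ be the subalgebra generated by all generators except $f_2$. On a monomial of $A'$, the operator $F_0$ is a sum over the pairs of factors. It replaces a pair according to the rule
\begin{equation}\label{join}
[T_k]_\xi\,[T_l]_\eta\ \longmapsto\ kl\,[T_{k+l-2}]_{\xi\eta},
\end{equation}
where the result is read as zero if $k+l-2>n$. This never produces $f_2$. So $F_0$ preserves $A'$, and there it lowers the number of factors by exactly one.

\emph{Step 3: the choice of $y$.} Put $j=\df u\ge1$. Define $y\in A'$ by
\[
y=\begin{cases}
f_3^{\,k-2}&\text{if }u=f_k,\\
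f_3^{\,k-2}\,b_2(e)&\text{if }u=b_k(e),\\
f_3^{\,k-2}\,b_2(e)\,b_2(e')&\text{if }u=a_k,\text{ where }\langle e,e'\rangle=1 .
\end{cases}
\]
In each case $y$ is a product of $j$ factors of defect one. It has the same type as $u$, and $\wt y=\wt u+2(j-1)$. We claim that
\begin{equation}\label{nonzero}
F_0^{\,j-1}y=c\,u\qquad\text{with }c>0 .
\end{equation}
The left hand side is a sum over all ways of merging the $j$ factors into one by \eqref{join}. The index of any intermediate generator is $2$ plus the number of factors $f_3$ merged into it. It is therefore at most $k\le n$, and it equals $k$ at the end. There are at most two odd factors and they keep their order, so no signs occur. Each term is thus a positive multiple of $u$, which proves \eqref{nonzero}.

\emph{Step 4: the relation.} We have $\wt y\le3n-2\le n^2\le r+1$, so $s=r+1-\wt y\ge0$. By Lemma \ref{projector},
\[
R=\sum_{m\ge0}\frac{(-1)^m}{m!\,(s+m)!}\;\alpha^{s+m}\widetilde F^{\,m}y
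\]
lies in the kernel of $\pi$. It is homogeneous for degree and weight, and has defect $j$. Each of its monomials has type at least that of $u$.

Consider a monomial of $R$. If it has two or more factors other than $\alpha$, then all its factors have defect less than $j$, so they precede $u$. Otherwise it is a power of $\alpha$ times a generator $v$ of defect $j$. If $v$ has larger type than $u$, then it precedes $u$.

The remaining monomials have the same type as $u$, so they come from the terms $\alpha^{s+m}F_0^my$. The monomials of $F_0^my\in A'$ have $j-m$ factors, which forces $m=j-1$. By \eqref{nonzero}, their sum is a nonzero multiple of $\alpha^{s+j-1}u$. Finally,
\[
s+j-1=r+2-\wt u-j=r+2-\deg u .
\]
So the equation $\pi(R)=0$ has the form \eqref{key}.
\end{proof}

\subsection{Cancelling the power of $\alpha$}

The exponent in \eqref{key} is small enough for the relation to determine $u$.

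\begin{proposition}\label{injective}
Let $3\le i\le r+2$. Multiplication by $\alpha^{r+2-i}$ is injective on $H^{i'}$ for all $i'<i$. It is injective on $H^i$ if $i\ge5$. For $i=4$, its kernel on $H^4$ is $\C f_3$.
\end{proposition}

\begin{proof}
Put $p=r+2-i$. The kernel of $\alpha^p$ is graded by weight. If $w\le i-2$, then $p\le r-w$, so $\alpha^p$ is injective on $H_w$ by \eqref{HL}. It remains to consider the classes of degree at most $i$ and weight at least $i-1$. They have defect $0$ or $1$, which leaves four cases.
\begin{itemize}
\item The class $\alpha^m$ with $2m=i-1$. Here $p+m=r+1-m\le r$, so $\alpha^{p+m}\ne0$.
\item The class $\alpha^m$ with $2m=i$. Here $m\ge2$ and $p+m=r+2-m\le r$, so again $\alpha^{p+m}\ne0$.
\item The classes $\alpha^mb_2(e)$ with $2m+3=i$. If $m\ge1$, then $p+m=r-1-m\le r-2$, and $\alpha^{p+m}$ is injective on $H_2$.
\item The class $\alpha^mf_3$ with $2m+4=i$. If $m\ge1$, then $p+m=r-2-m\le r-3$, and $\alpha^{p+m}$ is injective on $H_3$. If $m=0$, the class is in the kernel by \eqref{f3}.\qedhere
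\end{itemize}
\end{proof}

\section{Rigidity}

\subsection{Homomorphisms}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi\colon H\to H'=H^*(\M')$ be the homomorphism. We mark the classes and the rank of $\M'$ with primes. The integer $r$ is the same for both spaces. Multiplying each $H^i$ by $c^i$, with $c\in\C^\times$, is an automorphism which preserves weights, so we may assume that $\phi(\alpha)=\alpha'$.

We must show that $\phi(u)\in H'_{\wt u}$ for every generator $u$. We begin with the generators of degree $3$ and $4$.

All of $H^3(\M')$ has weight $2$, which settles the $b_2(e)$. By \eqref{f3}, $\phi(f_3)$ is killed by $\alpha'^{\,r-2}$. So it lies in $\C f_3'$ by Proposition \ref{injective}.

For the last generator of degree $4$, write
\[
\phi(a_2)=\mu_2\,a_2'+\mu_3\,f_3'+\mu_4\,\alpha'^{\,2},
\]
and choose $e,e'$ with $\langle e,e'\rangle=1$. Apply $\phi$ to \eqref{R1}. The left hand side becomes a class of weight $2r-2$. On the right, the component of weight $2r$ is $4\mu_4\alpha'^{\,r}$. Hence $\mu_4=0$.

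If $n'=2$, then $f_3'=0$ and we are done with $a_2$. If $n'\ge3$, then $r\ge8$ and we may apply $\phi$ to \eqref{R2}. The left hand side then has components of weights $2r-4$ and $2r-3$ only. On the right, the component of weight $2r-2$ is $4\mu_3^2\,\alpha'^{\,r-4}f_3'^{\,2}$. By Lemma \ref{numbers}(2), $\mu_3=0$.

Now let $\deg u\ge5$, and assume the claim for the generators preceding $u$. Put $p=r+2-\deg u$. By Theorem \ref{relations},
\[
\alpha'^{\,p}\,\phi(u)=\phi(Q_u)\in H'_{2p+\wt u}.
\]
So $\alpha'^{\,p}$ kills every component of $\phi(u)$ of weight other than $\wt u$. These components vanish by Proposition \ref{injective}, and the induction is complete.
\end{proof}

\subsection{Automorphisms and derivations}

\begin{proof}[Proof of Theorem \ref{aut}]
(1) Let $\phi\in\Aut(H)$. By Theorem \ref{main},
\[
\phi(\alpha)=c\,\alpha,\qquad\phi(b_2(e))=b_2(\tau e),\qquad\phi(a_2)=\mu\,a_2,\qquad\phi(f_3)=\lambda f_3
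\]
for some scalars $c,\mu,\lambda$ and some $\tau\in\GL(H^1(C))$. From \eqref{R1} and \eqref{a2} we get
\[
\langle\tau e,\tau e'\rangle=c\mu\,\langle e,e'\rangle ,
\]
so $\tau$ is a similitude. Take $\sigma=\tau/c$ and $t^2=c\,\nu(\sigma)$. Then $(t,\sigma)$ agrees with $\phi$ on $H^2\oplus H^3$. Composing with its inverse, we may assume that $c=1$ and $\tau=1$. It follows that $\mu=1$.

Suppose that $n\ge3$. The class $\alpha^{r-4}f_3^2$ is nonzero by Lemma \ref{numbers}(2). It has degree $2r$ and weight $2r-2$, so by \eqref{HL} it is a multiple of $\alpha^{r-2}a_2$. It is therefore fixed by $\phi$, and $\lambda^2=1$. After composing with $(-1,1)$ if necessary, we have $\lambda=1$.

For every $n$, the automorphism $\phi$ now fixes all generators of degree at most $4$. Let $\deg u\ge5$, and suppose that $\phi$ fixes the generators preceding $u$. Then \eqref{key} gives $\alpha^{r+2-\deg u}(\phi(u)-u)=0$, so $\phi(u)=u$ by Proposition \ref{injective}. Thus $\phi$ is the identity, which proves surjectivity.

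If $(t,\sigma)$ acts trivially on $H^2\oplus H^3$, then $\sigma=1$ and $t=\pm1$. The element $(-1,1)$ acts trivially when $n=2$. When $n\ge3$ it changes the sign of $f_3\ne0$.

(2) Let $\delta$ be a derivation of negative degree. Since $H^1=0$, the class $\delta\alpha$ is a scalar. It vanishes because $0=\delta(\alpha^{r+1})=(r+1)\alpha^r\delta\alpha$. Let $u\ne f_2$ be a generator, and suppose that $\delta$ kills the generators preceding $u$. Then \eqref{key} gives $\alpha^{r+2-\deg u}\,\delta u=0$. As $\deg\delta u<\deg u$, Proposition \ref{injective} shows that $\delta u=0$.

(3) The subalgebra $\Lambda$ is generated by the classes of degree one. So an isomorphism restricts to an isomorphism $\Lambda\to\Lambda'$, and it induces an isomorphism $H\to H'$ of the quotients by the ideals generated in degree one. Compose it with the inverse of the tensor product of these two maps. We obtain a $\Lambda$-linear automorphism $\phi$ of $H\otimes\Lambda$ which is the identity modulo $\Lambda^{>0}$.

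Suppose that $\phi\neq\mathrm{id}$. Choose the largest $m\ge1$ such that $\phi(u)-u\in H\otimes\Lambda^{\ge m}$ for all $u\in H$. Expand the component of $\phi(u)-u$ in $H\otimes\Lambda^m$ in a basis of $\Lambda^m$. The coefficients are derivations of $H$ of degree $-m$, not all zero. This contradicts (2).
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The isomorphism $\Psi^*$ preserves the grading by weight. For $\PGL_n$ this is Theorem \ref{main}, and for $\GL_n$ we first apply Theorem \ref{aut}(3). The claim follows from Theorem \ref{pw}.

(2) The derivations of degree $0$ form the Lie algebra of $\Aut(H)$. By the proof of Theorem \ref{aut}(1), this group acts on $H^2\oplus H^3$ with finite kernel. So such a derivation is determined by its restriction to $H^2\oplus H^3$. The derivation acting by $w$ on $H_w$ has the required restriction.

(3) Let $P'_\bullet$ be multiplicative, with $H=P'_{k-1}\oplus L^k$ for all $k$. Since $L^\bullet$ is multiplicative by \eqref{opposite}, the spaces $K_k=P'_k\cap L^k$ form a multiplicative grading which splits $P'_\bullet$. The identifications $H_k\cong L^k/L^{k+1}\cong K_k$ define an algebra automorphism of $H$. By Theorem \ref{main}, $K_k=H_k$.

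(4) Deligne's splitting $H^*(X)=\bigoplus I^{p,q}$ is multiplicative. Hence the operator acting by $p+q$ on $I^{p,q}$ is a derivation of degree $0$. On $H^2\oplus H^3$ it agrees with twice the weight derivation in the first case, and with the degree derivation in the second. By the proof of (2), it agrees with that derivation everywhere.

(5) This is the standard argument, see \cite{Mei}. Let $B$ be the base, which we may assume connected, and let $d_m$ be the first nonzero differential. It is determined by its restriction $H\to H^m(B)\otimes H$. Composing this with a linear form on $H^m(B)$ gives a derivation of $H$ of degree $1-m<0$. All of these vanish by Theorem \ref{aut}(2), a contradiction.
\end{proof}

\begin{remark}
The hypothesis on $H^2$ in Theorem \ref{main} is needed. Take $n=g=2$, so that $r=3$. The quotient of $H$ by the ideal generated by $H^2$ and $H^3$ is $\C[a_2]/(a_2^2)$, and $\alpha^4=0$. So there is an endomorphism with $\alpha\mapsto0$, $b_2(e)\mapsto0$ and $a_2\mapsto\alpha^2$. It does not preserve $P_2$.
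\end{remark}

\begin{remark}
The analogue of Theorem \ref{main} for $\SL_2$ is false, although $P=W$ holds there. For $g=2$, the Poincar\'e polynomial of $\M_\Dol(\SL_2)$ is $1+t^2+4t^3+2t^4+34t^5+2t^6$ by \cite{Hi}. The cohomology is the sum of $H$ and a $30$-dimensional variant part $U$ in degree $5$. The classes in $U$ have perversity $3$ by \cite{dCHM}, while the nonzero classes in $H^5=\alpha H^3$ have perversity $4$. Every class of degree $5$ is annihilated by all classes of positive degree. So for any nonzero linear map $\ell\colon U\to\alpha H^3$, the map which fixes $H$ and sends $v\in U$ to $v+\ell(v)$ is an algebra automorphism. It moves $P_3$.
\end{remark}

\begin{remark}
We have not treated punctured curves or other structure groups. Some restriction will be necessary there. For the four-punctured sphere in rank two, the cup product is trivial while $P_\bullet$ is a nontrivial filtration of $H^2$.
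\end{remark}

\end{document}
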